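\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\HH}{\mathbb H}
\newcommand{\W}{\mathbb W}
\newcommand{\gH}{\mathfrak H}
\newcommand{\gF}{\mathfrak F}
\newcommand{\gS}{\mathfrak S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\pp}{\mathsf p}
\newcommand{\nn}{\mathsf n}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\dG}{\mathrm d\Gamma}
\newcommand{\wick}[1]{{:}#1{:}}
\newcommand{\para}[1]{\medskip\noindent\textbf{#1}}
\newcommand{\step}[1]{\smallskip\noindent\textbf{#1}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\curl}{curl}
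\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\title[The Abelian Higgs measure from a charged Bose gas]{Derivation of the Abelian Higgs measure from the Gibbs state of a charged Bose gas in Two Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We derive the Abelian Higgs measure on $\T^2$ from the grand-canonical Gibbs state of bosons that are minimally coupled to the quantized electromagnetic field. No coupling is assumed to be small, and the Coulomb interaction may be included with its logarithmic singularity. The range of the repulsion and the ultraviolet length of the photons may shrink at any power rate slower than the thermal wavelength. The limit is singular with respect to the free fields, and its mass counterterm destroys the positivity of the magnetic Laplacian. We recover positivity at a second cutoff that depends on the gauge field, and let the centered zero mode absorb the remaining chemical potential. This gives the convergence of the relative free energy, and of the reduced density matrices jointly with Wilson loops in every Schatten class $\gS^p$, $p>1$.
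\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\para{Background and motivation.}
Near condensation, the long-wavelength modes of a Bose gas are so highly occupied that they should behave as a classical random field. This has been proved for nonlocal interactions in \cite{LNR15,FKSS17,LNR21,FKSS22,NZZ26}. For shrinking interactions it has led to derivations of the local theories $\Phi^4_2$ \cite{FKSS25,JR25,CKRT26}, $\Phi^4_3$ \cite{NZZ25} and $\mathcal P(\Phi)_2$ \cite{NYZ26}; see also \cite{Lia26b}. In each case the limit is a scalar field.

If the bosons are charged, the thermal radiation field fluctuates together with the order parameter. The expected limit is then the Ginzburg--Landau theory with a dynamical gauge field \cite{HLM74}, that is, the Abelian Higgs model. The corresponding principle for hot gauge theories is known as dimensional reduction \cite{Gin80,AP81}. To our knowledge, no gauge field measure has been derived from a many-body quantum Gibbs state. We give such a derivation on the two-dimensional torus.

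\para{The quantum model and the derivation problem.}
At inverse temperature $\lambda$ we consider the Gibbs state $Z_\lambda^{-1}e^{-\HH_\lambda}$ of the Pauli--Fierz operator
\[
\HH_\lambda=H_{\rm ph}+\lambda\sum_i(-i\nabla_i-A_\Lambda(x_i))^2+\lambda^2\sum_{i<j}(w_\eps+\theta v_{\rm C})(x_i-x_j)+\alpha\,\cN+\alpha'.
\]
Here $A_\Lambda$ is the quantized vector potential with momentum cutoff $\Lambda$, and $H_{\rm ph}$ is its free energy operator. The potential $w_\eps$ has range $\eps$ and integral $b>0$, and $v_{\rm C}$ is the periodic Coulomb potential. The only counterterms are a chemical potential $\alpha$ and a constant $\alpha'$.

The problem is to show that, as $\lambda,\eps,\Lambda^{-1}\to0$, this state converges to the measure with formal action
\begin{equation}\label{eq:action}
\int_{\T^2}\Big(\frac{|\curl A|^2}{2g^2}+|(\nabla-iA)u|^2+(1+m)|u|^2+\frac b2|u|^4\Big)+\frac\theta2\big\langle|u|^2,(-\Delta)^{-1}|u|^2\big\rangle .
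\end{equation}
For $\theta=0$ this is the Abelian Higgs model. For $\theta>0$ it also contains the electrostatic energy imposed by Gauss's law. Theorem~\ref{thm:main} solves the problem for all $g,b>0$, $\theta\ge0$ and $m\in\R$.

\para{Why the problem is delicate.}
Three obstacles are absent from the two-dimensional scalar theory.

First, the free Bose gas is not a usable reference. With $h=1-\Delta$, the operator $h^{-1/2}A\cdot\nabla h^{-1/2}$ is not Hilbert--Schmidt for any divergence-free $A\ne0$. By the Feldman--H\'ajek theorem, the magnetic Gaussian field is therefore singular with respect to the free one. The paramagnetic and diamagnetic terms both diverge with the density, and they cancel only by gauge invariance.

Second, the limiting magnetic field is a white noise. The magnetic Laplacian then needs a negative mass counterterm of order $\log\Lambda$. Its positivity and the diamagnetic inequality give no bound that is uniform in $\Lambda$.

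Third, the gauge field is integrated out and is not a fixed background. The matter partition function must be integrable against a Gaussian measure for every charge. Perturbation theory bounds its logarithm by a high power of the field, which is not enough.

\para{Relation to previous works.}
We draw on the treatment of non-summable interactions by Nam, Zhu and Zhu \cite{NZZ26}. They keep the singular interaction in its original positive form and use that positivity at a second cutoff. The centered zero mode absorbs a logarithmic chemical potential, at the price of a squared logarithm. We apply this idea to the Coulomb potential, which has the singularity of their case $\beta=2$: we discard the part beyond the thermal scale by positivity. Our treatment of the minimal coupling bears a resemblance to it: we use the positivity of $(-i\nabla-A)^2$ at a second cutoff that is polynomial in the size of the gauge field. The loss is then only the squared logarithm of that size, and this removes the second and third obstacles. Our passage from states to density matrices follows \cite{LNR21,NZZ26}.

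The classical model was constructed by Brydges, Fr\"ohlich and Seiler \cite{BFS}. The use of covariant Gaussian measures, renormalized determinants and diamagnetic bounds in a Nelson-type argument \cite{Nel66} goes back to their work. Recent constructions are \cite{BCCKM26,He26}, and \cite{BCHZ26} in the non-Abelian case. The Laplacian with white noise magnetic field was constructed in \cite{MM22}. We reprove the classical facts we need, because they must hold uniformly for Bose covariances.

Writing the free Gibbs state as a Gaussian mixture of coherent states is the basis of Liang's upper-symbol method \cite{Lia26a,Lia26b}, and our trial state follows that idea. The description of ideal bosons as a mixed Poisson process is due to Macchi \cite{Mac75}. We claim nothing new for the gas without a gauge field. For the mean-field dynamics of the Pauli--Fierz model with a fixed cutoff, see \cite{LP20}.

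\begin{remark}[Scope]
We work in the Coulomb gauge on the trivial bundle. The constant part of $A$ is an arbitrary external parameter and is not quantized. The photon cutoff is removed together with $\lambda$, not before it. We construct the limit directly and do not compare the finite parts of our counterterms with those in \cite{BFS,BCCKM26,He26}.
\end{remark}

\section{Setting and Main result}\label{sec:setting}

This section defines the quantum state and the classical measure, and states the theorem that connects them. The standard inequalities (F1)--(F5) that we use are listed in Appendix~\ref{app:facts}.

\subsection{Many-body framework}
Let $\T^2=\R^2/\Z^2$. Momenta $k,q$ range over $2\pi\Z^2$, and $\widehat f(k)=\int fe^{-ik\cdot x}$. On $\gH=L^2(\T^2)$ put $\pp=-i\nabla$ and $h=1+\pp^2$, with symbol $h(q)=\langle q\rangle^2$. We write $\gF$ for the bosonic Fock space, $\dG$ for second quantization, and $\cN=\dG(1)$. Throughout, $\lambda$ is small and $\ell_\lambda=|\log\lambda|$.

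Fix $g>0$ and $a\in\R^2$. Put $\nn_k=k^\perp/|k|$ for $k\neq0$, and let $\nn_0$ be a unit vector parallel to $a$. Let $(\phi_j)$ enumerate the fields $\sqrt2\,\nn_k\cos(k\cdot x)$ and $\sqrt2\,\nn_k\sin(k\cdot x)$, with one $k$ from each pair $\pm k\neq0$, and set $\omega_j=|k|$. For a real sequence $\xi=(\xi_j)$ and $L\ge1$ define
\begin{equation}\label{eq:A}
\begin{gathered}
A_L=a+g\sum_{\omega_j\le L}\omega_j^{-1}\xi_j\phi_j,\qquad c_L=g^2\sum_{0<|k|\le L}|k|^{-2},\\
U_L=|A_L|^2-c_L,\qquad V_L=-2A_L\cdot\pp+U_L .
\end{gathered}
\end{equation}
Since $A_L$ is divergence-free, $h+V_L+c_L=(\pp-A_L)^2+1$.

The photon space $\mathfrak K$ is the $L^2$-space of the variables $\xi_j$ with $\omega_j\le\Lambda$. The higher modes do not interact and are omitted. We put
\[
H_{\rm ph}=\frac12\sum_{\omega_j\le\Lambda}\big(-\hbar^2\omega_j^2\partial_{\xi_j}^2+\xi_j^2\big).
\]
Its potential part is $(2g^2)^{-1}\int|\curl A_\Lambda|^2$, and $\hbar/\lambda$ is the speed of light.

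Let $\Gamma$ be a state on $\mathfrak K\otimes\gF$, and let $f\in L^2(\T^2;\R)$ and $n\ge0$. We define the weighted density matrix $\Gamma^{(n)}_f$ on $\gH^{\otimes_sn}$ by
\[
\Tr\big(O\,\Gamma^{(n)}_f\big)=\Tr\Big(e^{i\langle f,\curl A_\Lambda\rangle}\sum_{i_1<\dots<i_n}O_{i_1\dots i_n}\,\Gamma\Big)\qquad(O\text{ bounded}).
\]
For $f=0$ this is the usual reduced density matrix. For an indicator function $f$, the weight is a Wilson loop.

\para{Free Gibbs state.}
Put $\gamma_\lambda(y)=\lambda/(e^{\lambda y}-1)$ and $\gamma_0(y)=1/y$. Let $G_\lambda(x-y)$ be the kernel of $\gamma_\lambda(h)$, and let $\rho_\lambda=G_\lambda(0)$. We write $\mu_\cC$ for the centered complex Gaussian measure with covariance $\cC$.

Let $\Psi_u$ be the projection onto the coherent vector $e^{-\|u\|^2/2\lambda}\bigoplus_n(u/\sqrt\lambda)^{\otimes n}/\sqrt{n!}$. In this state the particle positions form a Poisson process with intensity $|u|^2/\lambda$. For $H>0$ with $e^{-\lambda H}$ trace class, put $Z_H=\Tr e^{-\lambda\dG(H)}$. Glauber's formula \cite{Gla63}, applied in each eigenmode, reads
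\begin{equation}\label{eq:glauber}
\Gamma_H:=Z_H^{-1}e^{-\lambda\dG(H)}=\int\Psi_u\dd\mu_{\gamma_\lambda(H)}(u).
\end{equation}
The free operator is $\HH_0=H_{\rm ph}+\lambda\dG(h)$. Its partition function is $Z_0$ and its Gibbs state is $\Gamma_0=\Gamma_{\rm ph}\otimes\Gamma_h$.

\subsection{Renormalized interaction, Hamiltonian, and Gibbs state}
Let $w\in C_c(\R^2)$ be real and even, with $\widehat w\ge0$ and $b:=\int w>0$. Let $w_r$ be the periodization of $r^{-2}w(\cdot/r)$. The Coulomb potential is given by $\widehat v_{\rm C}(k)=|k|^{-2}$ and $\widehat v_{\rm C}(0)=0$. Fix $\theta\ge0$ and $m\in\R$, and set
\[
v=w_\eps+\theta v_{\rm C},\qquad\tau_r=\int w_rG_\lambda,\qquad e_r=\frac12\int w_rG_\lambda^2 .
\]
For $\theta>0$ the coefficients $\widehat v(k)$ are not summable. As in \cite{NZZ26}, we therefore keep the pair interaction in its original form:
\begin{equation}\label{eq:W}
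\W=\lambda^2\sum_{i<j}v(x_i-x_j)-b\rho_\lambda\lambda\cN+\frac b2\rho_\lambda^2+(m-\tau_\eps)(\lambda\cN-\rho_\lambda)-e_\eps .
\end{equation}
The gauge field contributes the vacuum energy $E_\Lambda$, where
\begin{equation}\label{eq:pi}
\begin{gathered}
\beta_\lambda(q,q')=\frac{\gamma_\lambda(h(q))-\gamma_\lambda(h(q'))}{h(q')-h(q)},\qquad
\pi_\lambda(k)=2\sum_q(\nn_k\cdot q)^2\beta_\lambda(q,q+k),\\
E_L=g^2\sum_{0<|k|\le L}|k|^{-2}\pi_\lambda(k).
\end{gathered}
\end{equation}
When $h(q)=h(q')$ the quotient means $-\gamma_\lambda'(h(q))$. The Hamiltonian and the Gibbs state are
\begin{equation}\label{eq:H}
\HH_\lambda=H_{\rm ph}+\lambda\dG\big((\pp-A_\Lambda)^2+1\big)+\big(\W-c_\Lambda\lambda\cN\big)+E_\Lambda,\qquad\Gamma_\lambda=Z_\lambda^{-1}e^{-\HH_\lambda}.
\end{equation}
The bracket $\W-c_\Lambda\lambda\cN$ is a multiplication operator, and it is bounded below by Theorem~\ref{thm:tail}. Thus $\HH_\lambda$ is defined as a sum of closed semibounded forms. Proposition~\ref{prop:lower} shows that $Z_\lambda<\infty$.

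We let $\lambda\downarrow0$ and assume that, for a fixed $\delta\in(0,\frac12]$,
\begin{equation}\label{eq:regime}
\eps\to0,\qquad\Lambda\to\infty,\qquad\lambda\eps^{-2}\le\lambda^\delta,\qquad\hbar\Lambda^2\le\lambda^\delta,\qquad\Lambda\le\lambda^{-1/\delta}.
\end{equation}
For $\hbar=\lambda$ this allows $\eps^{-1},\Lambda\le\lambda^{-\eta}$ with any $\eta<\frac12$. In that case Gauss's law corresponds to $\theta=g^2$. Constants $C$, and those implicit in $\lesssim$, may depend on $g,a,w,\theta,m,\delta$.

\subsection{Classical Abelian Higgs measure and main result}
Let $\PP$ be the law of independent standard Gaussian variables $\xi_j$, and write $A=A_\infty$. Then $\curl A$ is $g$ times a white noise with its zero mode removed.

In Section~\ref{sec:apriori} we show that $U_L$ and $V_L$ converge almost surely to limits $U$ and $V$. We also find a random constant $M\ge0$ with $h+V+M\ge\frac12$. The covariance $\cC_0=(h+V+M)^{-1}$ has kernel $G_0(x-y)+D(x,y)$ with $D$ continuous. Put $d(x)=D(x,x)$. With Wick products relative to $\mu_{\cC_0}$ and $\varrho=\wick{|u|^2}+d$, define
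\begin{equation}\label{eq:W0}
W_0=\frac b2\int\big(\wick{|u|^4}+4d\,\wick{|u|^2}+2d^2\big)+(m-M)\widehat\varrho(0)+\frac\theta2\sum_{k\ne0}\frac{|\widehat\varrho(k)|^2}{|k|^2}.
\end{equation}
The terms with $d$ convert the ordering to the free covariance $h^{-1}$. Thus $\varrho$ and the first integrand are the usual renormalizations of $|u|^2$ and $|u|^4$.

The polarization $\Pi_\lambda(k)=\pi_\lambda(k)-\rho_\lambda$ has a finite limit $\Pi_0(k)$ by Lemma~\ref{lem:ward}. For $\lambda\ge0$ and $L\le\infty$ put
\[
Y_{\lambda,L}=|a|^2\Pi_\lambda(0)+\sum_{0<|k|\le L}\big(|\widehat A(k)|^2-g^2|k|^{-2}\big)\Pi_\lambda(k).
\]
The renormalized value of $-\log\det(h+V+M)$ is
\begin{equation}\label{eq:Phi0}
\Phi_0=Y_{0,\infty}+\frac12\big\|h^{-1/2}(U+M)h^{-1/2}\big\|_{\gS^2}^2-\log{\det}_3\big(1+h^{-1/2}(V+M)h^{-1/2}\big).
\end{equation}
The measure with action \eqref{eq:action} is
\begin{equation}\label{eq:nu}
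\mathrm d\nu(\xi,u)=z_{\rm cl}^{-1}e^{\Phi_0-W_0}\dd\mu_{\cC_0}(u)\dd\PP(\xi).
\end{equation}

\begin{remark}[The auxiliary mass]
The measure does not depend on $M$. Replacing $M$ by $M+t$ with $t>0$ multiplies $\mu_{\cC_0}$ by $\det_2(1+t\cC_0)\exp(-t\int\wick{|u|^2})$, and subtracts $t\int\wick{|u|^2}+t\int d$ from $W_0$. Since $\partial_M\Phi_0=-\int d$, it also subtracts $t\int d+\log\det_2(1+t\cC_0)$ from $\Phi_0$. These three changes cancel. The proofs below use one particular $M$ and do not need this fact.
\end{remark}

\begin{theorem}[Main result]\label{thm:main}
Let $g>0$, $\theta\ge0$, $m\in\R$, $a\in\R^2$, and let $w$ be as above. Then $0<z_{\rm cl}<\infty$, and the following hold under \eqref{eq:regime}.
\begin{enumerate}
\item The relative free energy satisfies
\[
-\log\frac{Z_\lambda}{Z_0}\longrightarrow-\log z_{\rm cl}.
\]
\item For all $n\ge0$, $f\in L^2(\T^2;\R)$ and $p>1$,
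\[
n!\,\lambda^n(\Gamma_\lambda)^{(n)}_f\longrightarrow\int e^{i\langle f,\curl A\rangle}\,|u^{\otimes n}\rangle\langle u^{\otimes n}|\dd\nu\qquad\text{in }\gS^p(\gH^{\otimes_sn}).
\]
\end{enumerate}
\end{theorem}

\para{Strategy of proof.}
We pass through a classical measure $\nu_\lambda$, built on the Bose covariance in the field $A_\Lambda$. Section~\ref{sec:apriori} measures the size $R$ of the gauge field and introduces the second cutoff $\Lambda_1\le R^N$. Sections~\ref{sec:det} and~\ref{sec:int} bound the determinant and the interaction by essentially $\exp(C\log^2R)$, and show that $\nu_\lambda$ converges to $\nu$. Section~\ref{sec:tail} removes the Coulomb tail and compares particle configurations with the density $|u|^2$. Section~\ref{sec:free} then proves matching bounds on the free energy, with an error that is a power of $\lambda$. This rate gives the density matrices in Section~\ref{sec:dm}.

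\section{A priori estimates}\label{sec:apriori}

The aim of this section is to control the renormalized magnetic Laplacian uniformly in $\Lambda$. Subsection~\ref{sub:stoch} contains the probabilistic input. Subsection~\ref{sub:res} gives deterministic bounds and the choice of $M$. For forms on $H^{3/5}(\T^2)$ we use the norm
\[
\|X\|_*=\|\widetilde X\|,\qquad\widetilde X=h^{-3/10}Xh^{-3/10}.
\]

\subsection{Bounds on the gauge field}\label{sub:stoch}

\begin{lemma}[Convergence of the magnetic perturbation]\label{lem:stoch}
The limits $V=\lim V_L$ and $U=\lim U_L$ exist almost surely, and
\[
R_*:=\sup_{L\ge1}L^{1/25}\big(\|V-V_L\|_*+\|U-U_L\|_{H^{-1/5}}\big)
\]
satisfies $\|R_*\|_{L^p(\PP)}\lesssim p$ for all $p\ge1$.
\end{lemma}

\begin{proof}
Let $1\le L\le L'<\infty$.

\step{Step 1. The first-order part.}
Let $\mathcal A$ be a bounded, real, divergence-free field with frequencies $|k|>K\ge1$. Write $f_i$ for the part of $f$ with $2^i\le\langle q\rangle<2^{i+1}$. The operator $\mathcal A\cdot\pp$ is symmetric, so the derivative may be placed on the factor of lower frequency:
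\[
|\langle f_i,\mathcal A\cdot\pp f'_j\rangle|\le2^{1+\min(i,j)}\|\mathcal A\|_\infty\|f_i\|\|f_j'\|\le2^{1-(i+j)/10}\|\mathcal A\|_\infty\|f\|_{H^{3/5}}\|f'\|_{H^{3/5}}.
\]
The left side vanishes unless $2^{\max(i,j)}>K/4$. Hence $\|\mathcal A\cdot\pp\|_*\lesssim K^{-1/10}\|\mathcal A\|_\infty$.

Take for $\mathcal A$ the part of $A_{L'}-A_L$ with $K<|k|\le2K$, where $K\in\{L,2L,4L,\dots\}$. This Gaussian field has bounded pointwise variance. Bernstein's inequality $\|\mathcal A\|_\infty\lesssim K^{1/50}\|\mathcal A\|_{L^{100}}$ shows that $\|\mathcal A\|_\infty$ has $L^p(\PP)$-norm $\lesssim\sqrt p\,K^{1/50}$. Summing over $K$, we find that $\|(A_{L'}-A_L)\cdot\pp\|_*$ has $L^p(\PP)$-norm $\lesssim\sqrt p\,L^{-2/25}$.

\step{Step 2. The Wick square.}
Put $F=U_{L'}-U_L$. Wick's rule and (F5) give
\[
\E|\widehat F(k)|^2\lesssim\sum_{|q|>L}\langle q\rangle^{-2}\langle k-q\rangle^{-2}\lesssim L^{-1/5}\sum_q\langle q\rangle^{-9/5}\langle k-q\rangle^{-19/10}\lesssim L^{-1/5}\langle k\rangle^{-17/10}.
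\]
The summand $q=k$ accounts for the term linear in $a$. By (F4), $\|F\|_{H^{-1/5}}$ has $L^p(\PP)$-norm $\lesssim pL^{-1/10}$. Moreover, by (F5),
\[
\|F\|_*^2\le\|\widetilde F\|_{\gS^2}^2=\sum_{k,q}|\widehat F(k)|^2\langle q\rangle^{-6/5}\langle q+k\rangle^{-6/5}\lesssim\|F\|_{H^{-1/5}}^2 .
\]

\step{Step 3. The supremum.}
The limits therefore exist in every $L^p(\PP)$, and $\Delta_L=\|V-V_L\|_*+\|U-U_L\|_{H^{-1/5}}$ satisfies $\|\Delta_L\|_{L^p}\lesssim pL^{-2/25}$. It depends only on $n=\lfloor L^2/4\pi^2\rfloor$. For $p\ge100$ we get
\[
\E R_*^p\le\sum_{n\ge0}(Cp)^p(1+n)^{-p/50}\le(C'p)^p .
\]
This also gives almost sure convergence.
\end{proof}

\subsection{Resolvent bounds and the second cutoff}\label{sub:res}
For $R\ge2$ let $\cK_R$ be the set of symmetric forms $X$ with $\|X\|_*\le R$ and $h+X\ge\frac12$. It is convex and contains $0$. We write $x\lesssim_Ry$ if $x\le CR^\kappa y$ for an absolute constant $\kappa$.

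Let $\oint$ denote integration over the contour $\frac14+e^{\pm i\pi/4}\R_+$. It is normalized so that $\oint\gamma_\lambda(\zeta)(y-\zeta)^{-1}\dd\zeta=\gamma_\lambda(y)$ for $y\ge\frac12$. Put $\cG^X_\zeta=(h+X-\zeta)^{-1}$ and $\cG_\zeta=\cG^0_\zeta$, and define
\[
D_\lambda(X)=\gamma_\lambda(h+X)-\gamma_\lambda(h),\qquad
J_\lambda(X)=-\int_0^1t^2\oint\gamma_\lambda(\zeta)\Tr\big(X\cG_\zeta X\cG^{tX}_\zeta X\cG_\zeta\big)\dd\zeta\dd t .
\]
The trace is taken after conjugation by $h^{3/10}$.

\begin{lemma}[Covariance and third-order remainder]\label{lem:res}
Let $\lambda\in[0,1]$ and $X,X'\in\cK_R$. Then $h\lesssim_Rh+X$. In terms of the H\"older norm of the integral kernel,
\[
\|D_\lambda(X)-D_\lambda(X')\|_{C^{1/5}}+|J_\lambda(X)-J_\lambda(X')|\lesssim_R\|X-X'\|_* .
\]
As $\lambda\to0$, we have $D_\lambda(X)\to D_0(X)$ in $C^{1/5}$ and
\[
J_\lambda(X)\to J_0(X)=-\log{\det}_3(1+h^{-1/2}Xh^{-1/2}).
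\]
\end{lemma}

\begin{proof}
\step{Step 1. Resolvents.}
Young's inequality gives $\pm X\le Rh^{3/5}\le\frac12h+CR^{5/2}$. Together with $h+X\ge\frac12$, this yields $h\le CR^{5/2}(h+X)$. Operator monotonicity then gives $h^{3/5}\lesssim_R(h+X)^{3/5}$.

For $y\ge\frac12$ and $\zeta$ on or to the left of the contour, we have $|y-\zeta|\gtrsim y+|\zeta|$. Hence $S^X_\zeta:=h^{3/10}\cG^X_\zeta h^{3/10}$ satisfies $\|S^X_\zeta\|\lesssim_R1$. The resolvent identity gives
\begin{equation}\label{eq:T}
\cG^X_\zeta=\cG_\zeta-\cG_\zeta T_\zeta(X)\cG_\zeta,\qquad T_\zeta(X)=X-X\cG^X_\zeta X .
\end{equation}
Using also $\cG^X_\zeta-\cG^{X'}_\zeta=\cG^X_\zeta(X'-X)\cG^{X'}_\zeta$, we obtain
\[
\|T_\zeta(X)-T_\zeta(X')\|_*\lesssim_R\|X-X'\|_* .
\]
On the contour, $|\gamma_\lambda(\zeta)|\le1/\operatorname{Re}\zeta\lesssim|\zeta|^{-1}$, and $\gamma_\lambda(\zeta)\to\gamma_0(\zeta)$.

\step{Step 2. The kernel.}
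We have $|e^{iq\cdot x}-e^{iq\cdot x'}|^2\lesssim|x-x'|^{2/5}h(q)^{1/5}$ and
\[
\sum_qh(q)^{4/5}(h(q)+|\zeta|)^{-2}\lesssim(1+|\zeta|)^{-1/5}.
\]
So $x\mapsto\cG_\zeta\delta_x$ is a $C^{1/5}$ map into $H^{3/5}$, with norm $\lesssim(1+|\zeta|)^{-1/10}$. By \eqref{eq:T},
\[
D_\lambda(X)(x,y)=-\oint\gamma_\lambda(\zeta)\big\langle\cG_{\bar\zeta}\delta_x,T_\zeta(X)\cG_\zeta\delta_y\big\rangle\dd\zeta .
\]
The integrand has $C^{1/5}$-norm $\lesssim_R|\zeta|^{-6/5}$. The claims on $D_\lambda$ follow from Step 1 and dominated convergence.

\step{Step 3. The trace.}
We have
\[
\|S^0_\zeta\|_{\gS^3}^3\lesssim\sum_qh(q)^{9/5}(h(q)+|\zeta|)^{-3}\lesssim(1+|\zeta|)^{-1/5}.
\]
By \eqref{eq:T}, $S^X_\zeta=S^0_\zeta-S^0_\zeta\widetilde{T_\zeta(X)}S^0_\zeta$. The trace in $J_\lambda$ equals $\Tr(\widetilde XS^0_\zeta\widetilde XS^{tX}_\zeta\widetilde XS^0_\zeta)$. By H\"older's inequality in $\gS^3$, this trace and its Lipschitz constant in $X$ are $\lesssim_R(1+|\zeta|)^{-1/5}$. This gives the Lipschitz bound and the convergence.

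For $\lambda=0$ we close the contour to the left and pick up the residue at $\zeta=0$. With $K=h^{-1/2}Xh^{-1/2}$,
\[
J_0(X)=-\int_0^1t^2\Tr\big(K^3(1+tK)^{-1}\big)\dd t=-\log{\det}_3(1+K).\qedhere
\]
\end{proof}

\para{Second cutoff.}
Let $\kappa_0\ge3$ be an exponent that is valid in Lemma~\ref{lem:res}, and put $N=25(\kappa_0+3)$. With a large constant $R_0$, define
\begin{equation}\label{eq:second}
R=R_0+R_*,\qquad\Lambda_1=\min(\Lambda,R^N),\qquad M=c_{\Lambda_1},\qquad X=V_\Lambda+M,\qquad X_1=V_{\Lambda_1}+M .
\end{equation}
We allow $\Lambda=\infty$, and this choice defines the constant $M$ in \eqref{eq:nu}. For almost every $\xi$, the constant $M$ takes that value as soon as $\Lambda$ is large. By Lemma~\ref{lem:stoch},
\begin{equation}\label{eq:R}
\|R\|_{L^p(\PP)}\lesssim p,\qquad\E\,e^{t\log^2R}<\infty\quad\text{for all }t>0 .
\end{equation}

\begin{proposition}[Positivity with a logarithmic mass]\label{prop:pos}
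If $R_0$ is large enough, then $X,X_1\in\cK_{3R}$, $M\lesssim\min(\log R,\ell_\lambda)$, and
\begin{equation}\label{eq:close}
\|X-X_1\|_*+\|U_\Lambda-U_{\Lambda_1}\|_{H^{-1/5}}\le2R^{-\kappa_0-2}.
\end{equation}
\end{proposition}

\begin{proof}
The bound on $M$ follows from $c_L\lesssim\log(2L)$ and \eqref{eq:regime}. The left side of \eqref{eq:close} vanishes if $\Lambda_1=\Lambda$. Otherwise it is at most $2R\Lambda_1^{-1/25}=2R^{-\kappa_0-2}$.

Since $A_1=a$ is deterministic, we may choose $R_0$ so that $M\le R$ and so that $\|V_L\|_*,\|U_L\|_{H^{-1/5}}\le2R$ for all $L$. Now $h+X_1=(\pp-A_{\Lambda_1})^2+1\ge1$, so $X_1\in\cK_{3R}$. By Lemma~\ref{lem:res} and \eqref{eq:close},
\[
\pm(X-X_1)\le2R^{-\kappa_0-2}h\le CR^{-2}(h+X_1)\le\tfrac12(h+X_1).
\]
Hence $h+X\ge\frac12$.
\end{proof}

We put $\cC_\lambda=\gamma_\lambda(h+X)$ and $D=D_\lambda(X)$, and again $d(x)=D(x,x)$. Lemma~\ref{lem:res} with $X'=0$ gives
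\begin{equation}\label{eq:cov}
\cC_\lambda\le(h+X)^{-1}\lesssim_Rh^{-1},\qquad\cC_\lambda(x,y)=G_\lambda(x-y)+D(x,y),\qquad\|D\|_{C^{1/5}}\lesssim_R1 .
\end{equation}
For almost every $\xi$, the form $X$ converges to $V+M$ in $\|\cdot\|_*$. Hence $D$ converges uniformly to the kernel used in \eqref{eq:W0}, and $\cC_\lambda\to\cC_0$ weakly.

\section{Control of the magnetic determinant}\label{sec:det}

Here we show that the partition function of the ideal gas in the field $A_\Lambda$ has a limit and is uniformly integrable. For $L\in\{\Lambda_1,\Lambda\}$ put
\[
\Phi_{\lambda,L}=\log\frac{Z_{h+V_L+M}}{Z_h}+M\rho_\lambda-E_L,\qquad\Phi_\lambda=\Phi_{\lambda,\Lambda}.
\]

\begin{theorem}[Stability and convergence of the determinant]\label{thm:det}
If $R_0$ is large enough, then $\E\,e^{4\Phi_\lambda}\le C$, and $\Phi_\lambda\to\Phi_0$ in probability.
\end{theorem}

We first isolate the two lowest orders, where the divergent terms cancel. Set
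\[
\chi_\lambda(k)=\sum_q\beta_\lambda(q,q+k),\qquad Q_\lambda(F)=\frac12\sum_k\chi_\lambda(k)|\widehat F(k)|^2 .
\]
Lemma~\ref{lem:ward} and (F5) give
\begin{equation}\label{eq:chi}
0\le\chi_\lambda(k)\le\chi_0(k)\lesssim\langle k\rangle^{-3/2},\qquad\chi_\lambda(k)\to\chi_0(k).
\end{equation}

\begin{lemma}[Exact expansion]\label{lem:exp}
We have $\Phi_{\lambda,L}=Y_{\lambda,L}+Q_\lambda(U_L+M)+J_\lambda(V_L+M)$.
\end{lemma}

\begin{proof}
Let $X'=V_L+M$. This is a first-order operator with smooth coefficients, and $tX'\in\cK_{3R}$ for $t\in[0,1]$. Therefore
\[
\partial_t\log Z_{h+tX'}=-\Tr\big(X'\gamma_\lambda(h+tX')\big).
\]
In the contour integral for $\gamma_\lambda(h+tX')$ we insert
\[
\cG^{tX'}_\zeta=\cG_\zeta-t\cG_\zeta X'\cG_\zeta+t^2\cG_\zeta X'\cG^{tX'}_\zeta X'\cG_\zeta .
\]
We then evaluate the trace in the Fourier basis. The matrix of $X'$ is banded and $\lambda>0$, so the first two series converge absolutely. Integration in $t$ gives
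\[
\log\frac{Z_{h+X'}}{Z_h}=-\sum_qX'_{q,q}\gamma_\lambda(h(q))+\frac12\sum_{k,q}|X'_{q+k,q}|^2\beta_\lambda(q,q+k)+J_\lambda(X'),
\]
where $X'_{q+k,q}=-2\widehat A_L(k)\cdot q+\widehat U_L(k)+M\delta_{k,0}$.

By parity, the first term equals $-\rho_\lambda\big(\sum_k|\widehat A_L(k)|^2-c_L+M\big)$. In the second term, the substitution $q\mapsto-q-k$ preserves $\beta_\lambda(q,q+k)$. It reverses the sign of $\widehat A_L(k)\cdot q$, because $\widehat A_L(k)$ is a multiple of $\nn_k$. So the cross terms cancel, and the second term equals
\[
\sum_k|\widehat A_L(k)|^2\pi_\lambda(k)+Q_\lambda(U_L+M).
\]
Adding $M\rho_\lambda-E_L$ gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:det}]
\step{Step 1. The bound at the second cutoff.}
We have $h+X_1=(\pp-A_{\Lambda_1})^2+1$ and $\log Z_H=\sum_{n\ge1}n^{-1}\Tr e^{-n\lambda H}$. Hence (F3) gives $Z_{h+X_1}\le Z_h$. By Lemma~\ref{lem:ward},
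\[
\Phi_{\lambda,\Lambda_1}\le c_{\Lambda_1}\rho_\lambda-E_{\Lambda_1}=-g^2\sum_{0<|k|\le\Lambda_1}|k|^{-2}\Pi_\lambda(k)\lesssim\log^2R .
\]

\step{Step 2. The modes between the two cutoffs.}
The terms of $Y_{\lambda,L}$ that belong to different pairs $\pm k$ are independent and centered. Their variances are $\lesssim|k|^{-4}\log^2|k|$. By (F4), $\|Y_{\lambda,\infty}-Y_{\lambda,L}\|_{L^p}\lesssim pL^{-1/2}$. As in Step 3 of Lemma~\ref{lem:stoch}, the variable
\[
Y^*_\lambda=\sup_LL^{1/25}|Y_{\lambda,\infty}-Y_{\lambda,L}|
\]
satisfies $\|Y^*_\lambda\|_{L^p}\lesssim p$, uniformly in $\lambda$ and $R_0$. We fix $R_0$ so large that $\E\,e^{8Y_\lambda^*/R_0}\le2$.

If $\Lambda_1<\Lambda$, then $\Lambda_1^{-1/25}\le1/(2R_0)$, and so $|Y_{\lambda,\Lambda}-Y_{\lambda,\Lambda_1}|\le Y_\lambda^*/R_0$. By \eqref{eq:close}, \eqref{eq:chi} and Lemma~\ref{lem:res}, the other two terms in Lemma~\ref{lem:exp} change by at most $C$ when $\Lambda_1$ is replaced by $\Lambda$. In all cases,
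\[
\Phi_\lambda\le C\log^2R+Y_\lambda^*/R_0 .
\]
The Cauchy--Schwarz inequality and \eqref{eq:R} give $\E\,e^{4\Phi_\lambda}\le C$.

\step{Step 3. Convergence.}
Lemma~\ref{lem:ward} and dominated convergence give $Y_{\lambda,\Lambda}\to Y_{0,\infty}$ in $L^2(\PP)$. By \eqref{eq:chi} and Lemmas~\ref{lem:stoch} and~\ref{lem:res}, the other two terms converge almost surely to the corresponding terms of \eqref{eq:Phi0}.
\end{proof}

\section{Control of the classical interaction}\label{sec:int}

We now construct the intermediate measure $\nu_\lambda$ and identify its limit. For $\lambda>0$ and $0<r\le1$, put $\varrho=|u|^2-\rho_\lambda$ and
\[
S_r=\frac12\langle\varrho,w_r*\varrho\rangle-\tau_r\widehat\varrho(0)-e_r,\qquad
W_{\lambda,r}=S_r+(m-M)\widehat\varrho(0)+\frac\theta2\sum_{k\ne0}\frac{|\widehat\varrho(k)|^2}{|k|^2}.
\]
We write $W_\lambda=W_{\lambda,\eps}$ and $\mathrm d\QQ_\lambda=\mathrm d\mu_{\cC_\lambda}(u)\dd\PP(\xi)$, and we define the probability measure
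\[
\mathrm d\nu_\lambda=z_\lambda^{-1}e^{\Phi_\lambda-W_\lambda}\dd\QQ_\lambda .
\]

\begin{theorem}[Convergence of the classical measures]\label{thm:cl}
We have $z_\lambda\to z_{\rm cl}\in(0,\infty)$, and
\begin{equation}\label{eq:L2}
\|e^{\Phi_\lambda-W_\lambda}\|_{L^2(\QQ_\lambda)}\le C,
\end{equation}
also for $\lambda=0$. Let $P(u)$ be a polynomial in finitely many Fourier coefficients and their conjugates. If $|F_\lambda(\xi)|\le1$ and $F_\lambda\to F$ in probability, then $\int F_\lambda P\dd\nu_\lambda\to\int FP\dd\nu$.
\end{theorem}

In the next two lemmas $\xi$ is fixed, and Wick products refer to $\mu=\mu_{\cC_\lambda}$. Put $\Theta_n=(h^{-1/2})^{\otimes n}$. For a form $O$ on $\gH^{\otimes n}$, $n=1,2$, let
\[
I_n(O)=\wick{\langle u^{\otimes n},Ou^{\otimes n}\rangle},\qquad\|O\|_{(n)}=\|\Theta_nO\Theta_n\|_{\gS^2}.
\]
Wick's theorem and \eqref{eq:cov} give
\begin{equation}\label{eq:I}
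\|I_n(O)\|_{L^2(\mu)}\lesssim_R\|O\|_{(n)}.
\end{equation}
We have $\|O\|_{(1)}\lesssim\|O\|$, because $\Theta_1\in\gS^4$. If $O$ is multiplication by $\varphi(x-y)$, then $\|O\|_{(2)}^2=\sum_k|\widehat\varphi(k)|^2\chi_0(k)^2$. Let
\[
S_0=\frac b2I_2(\delta(x-y))+2bI_1(d)+b\int d^2 .
\]
For $\lambda=0$ this is the first term of \eqref{eq:W0}.

\begin{lemma}[Removal of the range]\label{lem:range}
For $0<r\le1$ we have $\|S_r-S_0\|_{L^2(\mu)}\lesssim_Rr^{1/6}$.
\end{lemma}

\begin{proof}
Since $\varrho=\wick{|u|^2}+d$, Wick's rule gives $S_r=\frac12I_2(w_r)+I_1(K_r)+k_r$. Here
\begin{align*}
K_r&=\big[w_r(x-y)\cC_\lambda(x,y)\big]+w_r*d-\tau_r,\\
k_r&=\frac12\iint w_r(x-y)\big(|\cC_\lambda(x,y)|^2+d(x)d(y)\big)-\tau_r\int d-e_r,
\end{align*}
and $[\,\cdot\,]$ denotes the operator with the given kernel. From $|\widehat w(rk)-b|\lesssim(r|k|)^{1/4}$ and \eqref{eq:chi} we get $\|w_r-b\delta\|_{(2)}\lesssim r^{1/4}$. Next,
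\begin{align*}
K_r-2bd={}&\big([w_rG_\lambda]-\tau_r\big)+d\,\big([w_r]-b\big)\\
&+\big[w_r(x-y)(D(x,y)-d(x))\big]+(w_r*d-bd).
\end{align*}
We estimate these four terms in $\|\cdot\|_{(1)}$.

The first is the Fourier multiplier $\int w_r(y)G_\lambda(y)(e^{-ik\cdot y}-1)\dd y$. By \eqref{eq:G} it is $\lesssim(r|k|)^{1/4}\log(2/r)$, so its norm is $\lesssim r^{1/4}\log(2/r)$. The second has norm at most
\[
\|\Theta_1\|_{\gS^4}\|d\|_\infty\|([w_r]-b)\Theta_1\|_{\gS^4}\lesssim_Rr^{1/4}.
\]
The last two have operator norm $\lesssim_Rr^{1/5}$, by Schur's test and \eqref{eq:cov}. Finally,
\begin{align*}
k_r-b\int d^2={}&\iint(w_rG_\lambda)(x-y)\big(\operatorname{Re}D(x,y)-d(x)\big)\\
&+\frac12\iint w_r(x-y)\big(|D(x,y)|^2+d(x)d(y)-2d(x)^2\big),
\end{align*}
which is $\lesssim_Rr^{1/5}\log(2/r)$ in absolute value. We conclude with \eqref{eq:I}.
\end{proof}

\begin{lemma}[Nelson bound with logarithmic dependence on the field]\label{lem:nelson}
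We have $\int e^{-4W_\lambda}\dd\mu\le e^{C\log^2R}$.
\end{lemma}

\begin{proof}
By \eqref{eq:G}, $|\tau_r|\lesssim\log(2/r)$ and $|e_r|\lesssim\log^2(2/r)$. We drop all nonzero modes, which are nonnegative, and let the zero mode absorb the linear term:
\[
W_{\lambda,r}\ge\frac b2\widehat\varrho(0)^2+(m-M-\tau_r)\widehat\varrho(0)-e_r\ge-C\big(\log(2/r)+\log R\big)^2 .
\]
Let $t\ge C_1\log^2R$ and $r=e^{-c_1\sqrt t}$, where $c_1$ is small and $C_1$ is then taken large. We obtain $W_{\lambda,r'}\ge1-t$ for all $r'\in[r,1]$. If $\eps\ge r$, it follows that $\mu(W_\lambda<-t)=0$.

If $\eps<r$, then Lemma~\ref{lem:range} gives $\|W_\lambda-W_{\lambda,r}\|_{L^2(\mu)}\le CR^\kappa r^{1/6}\le r^{1/12}$. By (F4),
\[
\mu(W_\lambda<-t)\le\mu\big(|W_\lambda-W_{\lambda,r}|>1\big)\le C\exp\big(-c\,e^{c_1\sqrt t/24}\big).
\]
Integration against $4e^{4t}\dd t$ gives $\int e^{-4W_\lambda}\dd\mu\le e^{4C_1\log^2R}+C$.
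\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cl}]
For $\lambda>0$, the bound \eqref{eq:L2} follows from Theorem~\ref{thm:det}, Lemma~\ref{lem:nelson}, \eqref{eq:R} and the Cauchy--Schwarz inequality.

Fix $\xi$ with $R<\infty$. We claim that $(W_\lambda,P)$ under $\mu_{\cC_\lambda}$ converges in law to $(W_0,P)$ under $\mu_{\cC_0}$. By Lemma~\ref{lem:range} we may replace $S_\eps$ by $S_0$. By \eqref{eq:I} and the uniform convergence of $d$, we may also replace $d$ by its limit.

Next, $\widehat\varrho(k)=I_1(e^{-ik\cdot x})+\widehat d(k)$ satisfies $\|\widehat\varrho(k)\|_{L^2(\mu)}^2\lesssim_R\chi_0(k)+|\widehat d(k)|^2$. So the Coulomb sum can be truncated with an error that is uniformly small in $L^1$. By \eqref{eq:I}, each remaining form can be replaced by one with finitely many Fourier modes, with a uniformly small error in $L^2$. What is left is a polynomial in finitely many Gaussian variables, whose coefficients and covariances converge. This proves the claim.

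Lemma~\ref{lem:nelson} gives uniform integrability, and hence
\[
\int Pe^{-W_\lambda}\dd\mu_{\cC_\lambda}\to\int Pe^{-W_0}\dd\mu_{\cC_0}\qquad\text{for almost every }\xi .
\]
By Theorem~\ref{thm:det}, the variable $F_\lambda e^{\Phi_\lambda}\int Pe^{-W_\lambda}\dd\mu_{\cC_\lambda}$ converges in probability. It is bounded in $L^{3/2}(\PP)$, by \eqref{eq:L2} and because $\|P\|_{L^6(\QQ_\lambda)}\le C_P$. Its expectation therefore converges. The choice $F_\lambda=P=1$ gives $z_\lambda\to z_{\rm cl}<\infty$, and $z_{\rm cl}>0$ because the integrand is positive. Fatou's lemma extends \eqref{eq:L2} to $\lambda=0$.
\end{proof}

We record a moment bound for later use. Given $\xi$, the variable $u(x)$ is Gaussian with variance $\rho_\lambda+d(x)$. Minkowski's inequality, \eqref{eq:R}, \eqref{eq:cov} and \eqref{eq:G} give
\begin{equation}\label{eq:mom}
\big\|\,\|u\|_{L^6}^2\big\|_{L^p(\QQ_\lambda)}\le Cp^{\kappa+1}\ell_\lambda\qquad(p\ge3).
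\end{equation}

\section{Vanishing of the Coulomb tail and of the particle noise}\label{sec:tail}

This section compares the quantum interaction with $W_\lambda$. Put $\W_M=\W-M(\lambda\cN-\rho_\lambda)$. Then $\Tr(\Psi_u\W_M)=W_\lambda(u)$. We show that a corresponding upper bound holds for the exponential.

\begin{theorem}[Exponential comparison in a coherent state]\label{thm:tail}
Let $\lambda$ be small and $0\le M\le c_\Lambda$. Then $\W_M\ge-C\ell_\lambda^2$. If $\|u\|_{L^6}^2\le\lambda^{-\delta/2}$, then
\[
\Tr\big(\Psi_ue^{-\W_M}\big)\le\exp\big(-W_\lambda(u)+C\lambda^{\delta/2}\big).
\]
\end{theorem}

\begin{proof}
\step{Step 1. Discarding the tail.}
Let $p_t$ be the heat kernel on $\T^2$, so that $v_{\rm C}=\int_0^\infty(p_t-1)\dd t$. Define
\[
v_1=v-\theta\int_0^\lambda p_t\dd t .
\]
Then $v\ge v_1$ pointwise. Moreover $\widehat v_1(0)=b-\theta\lambda\ge b/2$, and
\[
\widehat v_1(k)=\widehat w(\eps k)+\theta|k|^{-2}e^{-\lambda|k|^2}\ge0\qquad(k\neq0).
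\]
Hence $\|v_1\|_\infty=v_1(0)\lesssim\eps^{-2}+\ell_\lambda$, while $\|v_1\|_{L^1}\lesssim1$. By \eqref{eq:regime}, the self-energy $\sigma=\lambda v_1(0)/2$ satisfies $\sigma\lesssim\lambda^\delta$.

Write $\W_M=\lambda^2\sum_{i<j}v(x_i-x_j)-\alpha_1\lambda\cN+\alpha_0$, where $|\alpha_1|\lesssim\ell_\lambda$ and $|\alpha_0|\lesssim\ell_\lambda^2$. For a finite measure $\eta$ put
\[
\mathcal E(\eta)=\frac12\iint v_1(x-y)\dd\eta(x)\dd\eta(y)-\alpha_1\eta(\T^2)+\alpha_0 .
\]
With $\eta=\lambda\sum_i\delta_{x_i}$ we have
\begin{equation}\label{eq:tail}
\W_M\ge\mathcal E(\eta)-\sigma\eta(\T^2),\qquad0\le W_\lambda(u)-\mathcal E(|u|^2)\le\frac{\theta\lambda}2\|u\|_{L^4}^4 .
\end{equation}
The last bound is Young's inequality for the kernel $v-v_1$.

\step{Step 2. The zero mode.}
Keeping only $k=0$ in $\mathcal E$ gives
\[
\W_M\ge\frac b4\eta(\T^2)^2-C\ell_\lambda\eta(\T^2)-C\ell_\lambda^2\ge-C'\ell_\lambda^2 .
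\]

\step{Step 3. The particle noise.}
The functional $\mathcal E$ is convex, so it lies above its tangent at $|u|^2$. With $\psi=v_1*|u|^2-\alpha_1-\sigma$, this gives
\[
\W_M\ge\mathcal E(|u|^2)-\sigma\|u\|^2+\int\psi\dd\eta-\int\psi|u|^2 .
\]
In the state $\Psi_u$, the Poisson formula for the expectation of $\exp(-\int\psi\dd\eta)$ yields
\[
\Tr\big(\Psi_ue^{-\W_M}\big)\le\exp\Big(-\mathcal E(|u|^2)+\sigma\|u\|^2+\lambda^{-1}\int|u|^2\big(e^{-\lambda\psi}-1+\lambda\psi\big)\Big).
\]
By assumption, $\sigma\|u\|^2\lesssim\lambda^{\delta/2}$ and $\lambda\|\psi\|_\infty\lesssim\lambda^{\delta/2}$. Also $\|\psi\|_{L^3}\lesssim\|u\|_{L^6}^2+\ell_\lambda\lesssim\lambda^{-\delta/2}$. The last term in the exponent is therefore at most
\[
\lambda\|u\|_{L^6}^2\|\psi\|_{L^3}^2\lesssim\lambda^{1-3\delta/2}\le\lambda^{\delta/2}.
\]
The second part of \eqref{eq:tail} completes the proof.
\end{proof}

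\section{Quantum free energy}\label{sec:free}

We now compare $Z_\lambda/Z_0$ with $z_\lambda$ from both sides. This is where the quantum nature of the photons is treated. For $\omega_j\le\Lambda$ put
\[
s_j^-=\frac{\hbar\omega_j}{e^{\hbar\omega_j}-1},\qquad s_j^+=s_j^-+\frac{\hbar\omega_j}2 .
\]
Let $\PP^\pm$ be obtained from $\PP$ by giving these $\xi_j$ the variances $s_j^\pm$. In the state $\Gamma_{\rm ph}$, the coordinates have the law given by $\PP^+$. Glauber's formula, integrated over the momenta of the coherent states, gives
\begin{equation}\label{eq:ph}
\Gamma_{\rm ph}=\int\Sigma_\xi\dd\PP^-(\xi).
\end{equation}
Here $\Sigma_\xi$ is a state in which the coordinates are independent Gaussians with means $\xi_j$ and variances $\hbar\omega_j/2$.

We have $|s_j^\pm-1|\le\hbar\omega_j$, and so $\sum_j(s_j^\pm-1)^2\lesssim\hbar^2\Lambda^4\le\lambda^{2\delta}$. The explicit formulas
\begin{gather*}
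\E\Big(\frac{\mathrm d\PP^+}{\mathrm d\PP}\Big)^2=\prod_j\big(1-(s_j^+-1)^2\big)^{-1/2},\\
\log\frac{\mathrm d\PP^-}{\mathrm d\PP}=-\frac12\sum_j\Big[\Big(\frac1{s_j^-}-1\Big)(\xi_j^2-1)+\frac1{s_j^-}-1+\log s_j^-\Big]
\end{gather*}
therefore imply
\begin{equation}\label{eq:dens}
\Big\|\frac{\mathrm d\PP^+}{\mathrm d\PP}-1\Big\|_{L^2(\PP)}+\Big\|\log\frac{\mathrm d\PP^-}{\mathrm d\PP}\Big\|_{L^2(\PP)}\lesssim\lambda^\delta .
\end{equation}
Our trial state is
\[
\widetilde\Gamma_\lambda=\int\Sigma_\xi\otimes\Psi_u\dd\nu_\lambda(\xi,u).
\]

\begin{theorem}[Approximation of the Gibbs state]\label{thm:free}
For small $\lambda$,
\[
\Big|\log\frac{Z_\lambda}{Z_0}-\log z_\lambda\Big|\lesssim\lambda^{\delta/2},\qquad\|\Gamma_\lambda-\widetilde\Gamma_\lambda\|_{\gS^1}\lesssim\lambda^{\delta/4}.
\]
\end{theorem}

\subsection{Free-energy lower bound}

\begin{proposition}[Comparison by the Golden--Thompson inequality]\label{prop:lower}
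We have $Z_\lambda/Z_0\le z_\lambda+C\lambda^{\delta/2}$.
\end{proposition}

\begin{proof}
The operator $\HH_\lambda-H_{\rm ph}$ is bounded below. It is the direct integral over the photon coordinates of
\begin{equation}\label{eq:fiber}
\HH(\xi)=\lambda\dG(h+X)+\W_M-M\rho_\lambda+E_\Lambda .
\end{equation}
The sum does not depend on $M$, so we may use the value \eqref{eq:second} for each $\xi$. A first application of (F1) gives
\[
Z_\lambda\le\Tr(e^{-H_{\rm ph}})\int\Tr_{\gF}e^{-\HH(\xi)}\dd\PP^+(\xi).
\]
A second application, together with \eqref{eq:glauber}, gives
\[
\Tr_{\gF}e^{-\HH(\xi)}\le Z_h\,e^{\Phi_\lambda}\Tr\big(\Gamma_{h+X}e^{-\W_M}\big)=Z_h\,e^{\Phi_\lambda}\int\Tr\big(\Psi_ue^{-\W_M}\big)\dd\mu_{\cC_\lambda}(u).
\]
Let $\mathcal B$ be the event $\|u\|_{L^6}^2>\lambda^{-\delta/2}$. Markov's inequality and \eqref{eq:mom} with $p=\ell_\lambda^3$ give $\QQ_\lambda(\mathcal B)\le e^{-\ell_\lambda^3}$. By Theorem~\ref{thm:tail} and H\"older's inequality,
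\[
\frac{Z_\lambda}{Z_0}\le e^{C\lambda^{\delta/2}}\int\frac{\mathrm d\PP^+}{\mathrm d\PP}e^{\Phi_\lambda-W_\lambda}\dd\QQ_\lambda+e^{C\ell_\lambda^2}\Big\|\frac{\mathrm d\PP^+}{\mathrm d\PP}\Big\|_{L^2}\|e^{\Phi_\lambda}\|_{L^4}\,\QQ_\lambda(\mathcal B)^{1/4}.
\]
The integral is $z_\lambda+O(\lambda^\delta)$, by \eqref{eq:L2} and \eqref{eq:dens}. The last term is smaller than any power of $\lambda$, by Theorem~\ref{thm:det}.
\end{proof}

\subsection{Free-energy upper bound}

\begin{proposition}[Relative entropy of the trial state]\label{prop:upper}
We have
\[
\cH(\widetilde\Gamma_\lambda,\Gamma_\lambda)\le\log\frac{Z_\lambda}{Z_0}-\log z_\lambda+C\lambda^{\delta/2}.
\]
\end{proposition}

\begin{proof}
\step{Step 1. The energy.}
At fixed $\lambda$, the trace $\Tr(h\cC_\lambda)$ is bounded by a power of $R$. Indeed, $h\lesssim_Rh+X$ and $y\gamma_\lambda(y)\lesssim e^{-\lambda y/2}$. By \eqref{eq:L2} and \eqref{eq:mom}, the state $\widetilde\Gamma_\lambda$ thus has finite energy for both $\HH_0$ and $\HH_\lambda$. Hence (F2) gives
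\begin{equation}\label{eq:id}
\cH(\widetilde\Gamma_\lambda,\Gamma_\lambda)=\cH(\widetilde\Gamma_\lambda,\Gamma_0)+\Tr\big((\HH_\lambda-\HH_0)\widetilde\Gamma_\lambda\big)+\log\frac{Z_\lambda}{Z_0}.
\end{equation}
The average of the operator $V_\Lambda$ in the state $\Sigma_\xi$ is $V_\Lambda(\xi)+c_{\rm vac}$, where
\[
c_{\rm vac}=\frac{g^2\hbar}2\sum_{0<|k|\le\Lambda}|k|^{-1}\lesssim\hbar\Lambda\le\lambda^\delta .
\]
By \eqref{eq:fiber},
\begin{equation}\label{eq:en}
\Tr\big((\HH_\lambda-\HH_0)\widetilde\Gamma_\lambda\big)=\int\big(\langle u,Xu\rangle+W_\lambda-M\rho_\lambda+E_\Lambda+c_{\rm vac}\|u\|^2\big)\dd\nu_\lambda .
\end{equation}

\step{Step 2. The entropy.}
Write $\mathrm d\nu_\lambda=\mathrm d\nu^\xi(u)\dd\bar\nu(\xi)$ and $\Gamma^\xi=\int\Psi_u\dd\nu^\xi(u)$. By \eqref{eq:ph} and the convexity inequality in (F2),
\[
\cH(\widetilde\Gamma_\lambda,\Gamma_0)\le\cH_{\rm cl}(\bar\nu,\PP^-)+\int\cH(\Gamma^\xi,\Gamma_h)\dd\bar\nu(\xi).
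\]
For each $\xi$ we change the reference state to the magnetic one. Then \eqref{eq:glauber} and (F2) give
\begin{align*}
\cH(\Gamma^\xi,\Gamma_h)+\int\langle u,Xu\rangle\dd\nu^\xi&=\cH(\Gamma^\xi,\Gamma_{h+X})-\log\frac{Z_{h+X}}{Z_h}\\
&\le\cH_{\rm cl}(\nu^\xi,\mu_{\cC_\lambda})-\log\frac{Z_{h+X}}{Z_h}.
\end{align*}

\step{Step 3. Conclusion.}
We add \eqref{eq:en} and use the chain rule for the classical relative entropy. The first two terms on the right of \eqref{eq:id} are then at most
\[
\cH_{\rm cl}(\nu_\lambda,\QQ_\lambda)+\int(W_\lambda-\Phi_\lambda)\dd\nu_\lambda+\int\Big(c_{\rm vac}\|u\|^2-\log\frac{\mathrm d\PP^-}{\mathrm d\PP}\Big)\dd\nu_\lambda .
\]
The first two terms here add up to $-\log z_\lambda$. The last integral is $\lesssim\lambda^\delta\ell_\lambda$, by \eqref{eq:L2}, \eqref{eq:mom} and \eqref{eq:dens}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:free} and of Theorem~\ref{thm:main}(1)]
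By Theorem~\ref{thm:cl}, $z_\lambda\to z_{\rm cl}\in(0,\infty)$. Since relative entropy is nonnegative, Propositions~\ref{prop:lower} and~\ref{prop:upper} give the first estimate, and hence Theorem~\ref{thm:main}(1). They also give $\cH(\widetilde\Gamma_\lambda,\Gamma_\lambda)\lesssim\lambda^{\delta/2}$. Pinsker's inequality yields the second estimate.
\end{proof}

\section{Convergence of density matrices}\label{sec:dm}

It remains to prove Theorem~\ref{thm:main}(2). We first replace the Gibbs state by the trial state, and then pass to the limit in the classical moments. Constants may now depend on $n$.

\begin{proposition}[Reduction to the trial state]\label{prop:dm}
For all $n\ge0$ and $f\in L^2(\T^2;\R)$,
\[
n!\,\lambda^n\big\|(\Gamma_\lambda)^{(n)}_f-(\widetilde\Gamma_\lambda)^{(n)}_f\big\|_{\gS^1}\lesssim\lambda^{\delta/8}\ell_\lambda^n .
\]
\end{proposition}

\begin{proof}
The operator $\cN$ commutes with $\HH_\lambda$, and replacing $m$ by $m-1$ subtracts $\lambda\cN-\rho_\lambda$ from $\HH_\lambda$. Theorem~\ref{thm:main}(1) for both masses therefore gives $\Tr(e^{\lambda\cN-\rho_\lambda}\Gamma_\lambda)\le C$. It follows that $\Tr((\lambda\cN)^{2n}\Gamma_\lambda)\lesssim\ell_\lambda^{2n}$. The same bound holds for $\widetilde\Gamma_\lambda$, by $\Tr((\lambda\cN)^{2n}\Psi_u)\lesssim(1+\|u\|^2)^{2n}$, \eqref{eq:L2} and \eqref{eq:mom}.

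The measure $\nu_\lambda$ is invariant under a constant phase rotation of $u$, so $\widetilde\Gamma_\lambda$ also commutes with $\cN$. Let $\Gamma_j$ and $\widetilde\Gamma_j$ be the $j$-particle blocks of the two states. For $\|O\|\le1$, the operator in the definition of $\Gamma^{(n)}_f$ has norm at most $j^n/n!$ on that block. By duality and the Cauchy--Schwarz inequality, the quantity to be estimated is at most
\[
\sum_j(\lambda j)^n\|\Gamma_j-\widetilde\Gamma_j\|_{\gS^1}\le\|\Gamma_\lambda-\widetilde\Gamma_\lambda\|_{\gS^1}^{1/2}\Big(\Tr\big[(\lambda\cN)^{2n}(\Gamma_\lambda+\widetilde\Gamma_\lambda)\big]\Big)^{1/2}.
\]
Now apply Theorem~\ref{thm:free}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(2)]
The functions $\omega_j^{-1}\curl\phi_j$ are orthonormal. Let $f_j$ be the corresponding coefficients of $f$. Then
\[
\mathsf M_\lambda:=n!\,\lambda^n(\widetilde\Gamma_\lambda)^{(n)}_f=\int F_\lambda\,|u^{\otimes n}\rangle\langle u^{\otimes n}|\dd\nu_\lambda,
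\]
where
\[
F_\lambda=\exp\Big(\sum_{\omega_j\le\Lambda}\big(igf_j\xi_j-\tfrac14g^2\hbar\omega_jf_j^2\big)\Big).
\]
Since $\hbar\Lambda\to0$, we have $F_\lambda\to e^{i\langle f,\curl A\rangle}$ in probability. By Theorem~\ref{thm:cl}, the Fourier matrix elements of $\mathsf M_\lambda$ converge to those of the claimed limit $\mathsf M_0$.

Let $\psi\in\gH^{\otimes_sn}$. Wick's theorem gives $\int|\langle\psi,u^{\otimes n}\rangle|^2\dd\mu_{\cC_\lambda}=n!\langle\psi,\cC_\lambda^{\otimes n}\psi\rangle$. Hence (F4), \eqref{eq:R} and \eqref{eq:cov} yield $\|\langle\psi,u^{\otimes n}\rangle\|_{L^4(\QQ_\lambda)}\lesssim\|\Theta_n\psi\|$. By \eqref{eq:L2},
\[
|\langle\psi,\mathsf M_\lambda\psi'\rangle|\lesssim\|\Theta_n\psi\|\,\|\Theta_n\psi'\|,
\]
also for $\lambda=0$. Thus $\mathsf M_\lambda=\Theta_nO_\lambda\Theta_n$, where the operators $O_\lambda$ are uniformly bounded and converge weakly to $O_0$.

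For $p>1$ we have $\Theta_n\in\gS^{2p}$. Approximating $\Theta_n$ in that norm by operators of finite rank gives $\mathsf M_\lambda\to\mathsf M_0$ in $\gS^p$. Proposition~\ref{prop:dm} completes the proof.
\end{proof}

\appendix

\section{Useful estimates and the polarization of the ideal gas}

\subsection{Standard inequalities}\label{app:facts}
We use the following known results.

\begin{itemize}
\item[(F1)] \emph{Golden--Thompson inequality} \cite{Sim05,Kat78}. Let $S$ and $T$ be self-adjoint and bounded below, with densely defined form sum. Then $\Tr e^{-(S+T)}\le\Tr(e^{-T/2}e^{-S}e^{-T/2})$.

\item[(F2)] \emph{Relative entropy} \cite{OP93}. The relative entropy $\cH(\Gamma,\Gamma')=\Tr\Gamma(\log\Gamma-\log\Gamma')$ satisfies Pinsker's inequality $\|\Gamma-\Gamma'\|_{\gS^1}^2\le2\cH(\Gamma,\Gamma')$. If $Z=\Tr e^{-H}<\infty$ and $\Gamma$ has finite energy, then
\[
\cH(\Gamma,Z^{-1}e^{-H})=\Tr(H\Gamma)+\Tr(\Gamma\log\Gamma)+\log Z .
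\]
For measurable families of states and probability measures $\nu,\mu$, joint convexity gives
\[
\cH\Big(\int\Gamma_\omega\dd\nu,\int\Gamma'_\omega\dd\mu\Big)\le\cH_{\rm cl}(\nu,\mu)+\int\cH(\Gamma_\omega,\Gamma'_\omega)\dd\nu ,
\]
where $\cH_{\rm cl}$ is the classical relative entropy.

\item[(F3)] \emph{Diamagnetic inequality} \cite{Sim79}. For every smooth real vector field $\mathcal A$ and $t>0$, we have $\Tr e^{-t(\pp-\mathcal A)^2}\le\Tr e^{-t\pp^2}$.

\item[(F4)] \emph{Hypercontractivity} \cite{Jan97}. Let $P$ be a Gaussian polynomial of degree at most $n$, or an $L^2$-limit of such, with values in a Hilbert space. Then $\|P\|_{L^p}\le(p-1)^{n/2}\|P\|_{L^2}$ for $p\ge2$. For $n=4$, the probability that $|P|>t\|P\|_{L^2}$ is therefore at most $Ce^{-c\sqrt t}$.

\item[(F5)] \emph{Lattice convolution} (see \cite[Appendix A]{NZZ26}). If $s,s'<2<s+s'$, then
\[
\sum_q\langle q\rangle^{-s}\langle k-q\rangle^{-s'}\lesssim\langle k\rangle^{2-s-s'}.
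\]
\end{itemize}

\subsection{The free kernel and the Ward cancellation}
We have $G_\lambda=\lambda\sum_{n\ge1}e^{-n\lambda}p_{n\lambda}$ and $0\le p_t(x)\lesssim1+\min(t^{-1},|x|^{-2})$, where $|x|$ is the distance to $0$ on $\T^2$. This majorant decreases in $t$, so comparison with an integral gives
\begin{equation}\label{eq:G}
0\le G_\lambda(x)\lesssim\log(2/|x|),\qquad\rho_\lambda\lesssim\ell_\lambda .
\end{equation}

\begin{lemma}[Cancellation of the paramagnetic and diamagnetic terms]\label{lem:ward}
We have $0\le\beta_\lambda\le\beta_0$, and $\beta_\lambda\to\beta_0$ pointwise. Moreover, $|\Pi_\lambda(k)|\lesssim\log(2+|k|)$, and $\Pi_0(k)=\lim_{\lambda\to0}\Pi_\lambda(k)$ exists for every $k$.
\end{lemma}

\begin{proof}
Put $y=h(q)$, $y'=h(q')$ and $\mathsf s(x)=\sinh(x)/x$. A direct computation gives
\[
\beta_\lambda(q,q')=\frac1{yy'}\,\frac{\mathsf s(\lambda(y'-y)/2)}{\mathsf s(\lambda y/2)\,\mathsf s(\lambda y'/2)} .
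\]
The function $\mathsf s$ is even, at least $1$, and increasing on $\R_+$. Since $|y'-y|\le\max(y,y')$, the claims on $\beta_\lambda$ follow.

Expanding $\gamma_\lambda$ in a geometric series gives
\[
\beta_\lambda(q,q')=\lambda\sum_{t\in\{\lambda,2\lambda,\dots\}}t\int_0^1e^{-t(sy'+(1-s)y)}\dd s .
\]
For $q'=q+k$ we have $sy'+(1-s)y=1+|q+sk|^2+s(1-s)|k|^2$ and $\nn_k\cdot q=\nn_k\cdot(q+sk)$. Hence $\Pi_\lambda(k)=\lambda\sum_{n\ge1}\varphi_k(n\lambda)$, with
\[
\varphi_k(t)=e^{-t}\int_0^1\Big(e^{-ts(1-s)|k|^2}\sum_q2t\big(\nn_k\cdot(q+sk)\big)^2e^{-t|q+sk|^2}-\sum_qe^{-t|q|^2}\Big)\dd s .
\]
Both lattice sums equal $(4\pi t)^{-1}+O(1)$, uniformly in $s$, $k$ and $t$. For $t\le1$ this follows from Poisson summation, and for $t\ge1$ both sums are bounded. Therefore
\[
|\varphi_k(t)|\lesssim e^{-t}\big(1+\min(|k|^2,t^{-1})\big).
\]
This majorant is decreasing, with integral $\lesssim\log(2+|k|)$. The Riemann sums thus obey the same bound. Since $\varphi_k$ is continuous, they converge to $\int_0^\infty\varphi_k(t)\dd t$.
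\end{proof}

\end{document}
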